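\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hD}{\widehat{D}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Der}{Der}

\title{Gluing obstructed spheres and rational curves on open varieties}
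\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A nodal holomorphic curve that is not regular can in general be glued only in the domain of a Kuranishi chart. We prove a gluing theorem for obstructed genus zero curves through a very general point of a projective manifold, and use it to carry out bend and break on open varieties. It follows that the complement of a simple normal crossing divisor $D\subset X$ is covered by affine lines exactly when $K_X+D$ is not pseudoeffective, and that the smooth locus of every klt Fano variety is rationally connected. Keel and McKernan proved these statements for surfaces. We also deduce that genus zero Gromov-Witten invariants determine the pseudoeffective threshold of a polarized uniruled manifold.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the gluing of genus zero holomorphic curves that are not regular. The gluing theorem of \cite[Chapter 10]{MS}, and its $C^1$ refinement by Castellano \cite{Cas}, smooth the nodes of a curve whose linearized Cauchy-Riemann operator is onto. Any other curve is glued in a thickened moduli space, and the glued curves need not lie on the zero set of the Kuranishi section. This suffices for a virtual fundamental class, but it does not produce holomorphic curves. The difficulty is most visible for open varieties. Bend and break takes place in a compactification, and the bubble trees that it yields may have obstructed components inside the boundary.

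We show that on a projective manifold such a tree can be glued if one component passes through a very general point and the remaining bubbles can be glued over a disc in that component. The bubbles may be arbitrarily obstructed. The proof is algebraic and applies to integrable complex structures only.

\subsection{Statement of main results}

A complex variety $U$ is \textit{$\A^1$-uniruled} if there is a dominant morphism $\A^1\times S\to U$ that is nonconstant on a general $\A^1\times\{s\}$. Our first result is the logarithmic form of the uniruledness criterion of \cite{MM,BDPP}.

\begin{theorem}\label{logthm}
Let $X$ be a smooth complex projective variety and $D$ a reduced simple normal crossing divisor. Then $X\setminus D$ is $\A^1$-uniruled if and only if $K_X+D$ is not pseudoeffective. In particular, a smooth affine variety is $\A^1$-uniruled if and only if its log Kodaira dimension is $-\infty$.
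\end{theorem}

If $D$ is the exceptional divisor of a resolution of klt singularities, the last point of contact with $D$ can be removed as well.

\begin{theorem}\label{fanothm}
Let $(Y,\Delta)$ be a complex projective klt pair, and let $Y^{sm}$ be the smooth locus of $Y$.
\begin{enumerate}[(i)]
\item If $K_Y+\Delta$ is not pseudoeffective, then a general point of $Y$ lies on a rational curve $f:\PP^1\to Y^{sm}$.
\item If $-(K_Y+\Delta)$ is nef and big, then two general points of $Y$ lie on a rational curve $f:\PP^1\to Y^{sm}$.
\end{enumerate}
If $\sum(1-\frac1{m_i})B_i\leq\Delta$, with the $B_i$ distinct prime divisors and the $m_i$ positive integers, then in both cases $f$ can be chosen so that each divisor $f^*B_i$ is divisible by $m_i$.
\end{theorem}

The last assertion says that klt Fano orbifolds are rationally connected in the sense conjectured by Campana \cite{Cam}.

The curves of Theorem \ref{fanothm} are visible in Gromov-Witten theory. For a uniruled projective manifold $X$ and an ample $\Q$-divisor $H$, put
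\[a(X,H)=\min\{t : K_X+tH\text{ is pseudoeffective}\}>0.\]
For $\beta\in H_2(X;\Z)$ with $c_1(\beta)\geq2$, let $N_\beta=\langle\tau_{c_1(\beta)-2}\,pt\rangle_{0,\beta}$ be the genus zero descendant invariant with one point constraint.

\begin{theorem}\label{gwthm}
With this notation,
\[a(X,H)=\max\Big\{\frac{c_1(\beta)}{H\cdot\beta} : N_\beta\neq0\Big\}.\]
If $c_1(\beta)=a(X,H)\,H\cdot\beta$, then $N_\beta\geq0$, with strict inequality exactly when $\beta$ is the class of a free rational curve. In particular $a(X,H)$ is an invariant of the symplectic manifold $(X,\omega)$, where $\omega$ is a K\"ahler form in the class $H$.
\end{theorem}

This is a quantitative form of the theorem of Koll\'ar and Ruan that uniruledness is a symplectic invariant (see \cite{Vo}). The main technical result behind all three theorems is the gluing theorem, Theorem \ref{gluethm}.

\begin{remark}
For surfaces, Theorem \ref{logthm} and the rational connectedness of the smooth locus of a log del Pezzo surface are due to Keel and McKernan \cite{KM}, building on work of Miyanishi and others. To our knowledge the corresponding conjectures were open in every dimension at least three. Tian \cite{Ti} records the case of terminal Fano threefolds as a missing input in the symplectic study of rational connectedness.

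Several weaker statements were known in all dimensions. If $K_X+D$ is not nef, there is an affine line in some stratum of $(X,D)$ \cite{LZ,Sv}. Log Fano varieties are rationally connected by curves that may meet the singular locus \cite{Zh,HM}. Their smooth loci have finite fundamental group \cite{Brn} and contain free curves of possibly high genus \cite{JLR}. Special classes of log pairs and orbifolds are treated in \cite{CZ,CLT}.

Some of our steps adapt known arguments. Lemma \ref{trunc} is the truncation method of Grinberg-Kazhdan and Drinfeld \cite{GK,Dr}. Proposition \ref{bb} is the argument of Miyaoka and Mori \cite{MM}, keeping track of the discs that bubble. Lemma \ref{strata} follows the analysis of dual complexes by de Fernex, Koll\'ar and Xu \cite{dFKX}. The use of equivariant volumes in Section \ref{gwsection} goes back to Givental and Braverman \cite{Gi,Brv}. The new ingredients are Theorem \ref{gluethm} and the induction in Section \ref{movesection}.\hfill$\Diamond$
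\end{remark}

Section \ref{background} fixes notation and states the results that we quote. Section \ref{affinelines} proves Theorem \ref{logthm} assuming the gluing theorem. Section \ref{smoothlocus} deduces Theorems \ref{fanothm} and \ref{gwthm}. Section \ref{gluing} proves the gluing theorem. It depends only on Sections \ref{polysection} and \ref{truncsection} and can be read directly after them.

\section{Background in pairs and curves}\label{background}

Varieties are irreducible and are defined over $\C$ unless another field is named. We abbreviate simple normal crossing to snc, and use the terminology of \cite{Ko13} for pairs.

\subsection{Pairs and the minimal model program}

\begin{definition}
A \textbf{standard pair} is a projective dlt pair $(W,B)$ with
\[B=\sum_{j\in I}D_j+\sum_i\Big(1-\frac1{m_i}\Big)B_i,\]
where the $D_j$ and $B_i$ are distinct prime divisors and the $m_i\geq2$ are integers. A \textbf{stratum} is $W$ itself or an irreducible component of an intersection of some of the $D_j$. A closed subset is \textbf{negligible} if it has codimension at least two and contains no stratum.
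\end{definition}

The strata other than $W$ are the log canonical centers. They are normal, and distinct components of the same intersection are disjoint. Adjunction makes each stratum a dlt pair $(V,B_V)$ whose strata are the strata of $W$ contained in $V$ \cite[Section 4.2]{Ko13}. The snc locus $W^\circ$ of $(W,B)$ has negligible complement. We use the following results.

\begin{enumerate}[(M1)]
\item (\cite{Am,Fu}) Let $(W,B)$ be dlt and let $\phi:W\to Z$ be projective with $-(K_W+B)$ $\phi$-ample. Then $R^1\phi_*\mathcal I_T=0$ for every union of strata $T$. If $\phi_*\OO_W=\OO_Z$, it follows that $T\to\phi(T)$ has connected fibers. Hence, for two such unions,
\begin{equation}\label{conn}
\phi(T_1\cap T_2)=\phi(T_1)\cap\phi(T_2).
\end{equation}
\item (\cite{BCHM}, \cite[Section 3]{Bi}) Let $(W,B)$ be dlt and let $\mu:X\to W$ be a projective log resolution that is an isomorphism over $W^\circ$. Let $B_X$ be the strict transform of $B$ plus the reduced exceptional divisor. Then $K_X+B_X=\mu^*(K_W+B)+E$, where $E\geq0$ has support equal to the exceptional divisor. There is a finite $(K_X+B_X)$-minimal model program over $W$, through $\Q$-factorial dlt pairs, that contracts $E$. It ends with a small crepant morphism to $W$.
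\item (\cite{BCHM}) A klt pair has a small $\Q$-factorial modification. If $(Y,\Theta)$ is projective, $\Q$-factorial and klt, and $K_Y+\Theta$ is not pseudoeffective, then the minimal model program with scaling of an ample divisor ends with a Mori fiber space. If $(Y,\Theta)$ is projective and klt, $\Theta$ is a big $\Q$-divisor and $K_Y+\Theta$ is pseudoeffective, then a multiple of $K_Y+\Theta$ is effective.
\item (\cite{BDPP}) A divisor on a projective manifold fails to be pseudoeffective if and only if it has negative degree on the members of some covering family of curves.
\end{enumerate}

\subsection{Log lines}

For a standard pair $(W,B)$, let $\mathcal W$ be the smooth Deligne-Mumford stack obtained from $W^\circ$ by taking the $m_i$-th root of each $B_i$. A map from a smooth curve to $W^\circ$, with image in no $B_i$, lifts to $\mathcal W$ exactly when the pullback of each $B_i$ is divisible by $m_i$. The line bundles $\OO(D_j)$ with their sections define a smooth morphism
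\begin{equation}\label{artin}
\mathcal W\to\mathcal A:=[\A^1/\Gm]^I.
\end{equation}
Its relative tangent bundle is $T^{\log}=T_{\mathcal W}(-\log\sum D_j)$.

\begin{definition}
A \textbf{log line} with contact orders $v=(v_j)_{j\in I}$ is a nonconstant map $f:\PP^1\to\mathcal W$ such that $f^*D_j=v_j\cdot\infty$ for all $j$. Its \textbf{end stratum} is the smallest stratum containing $f(\infty)$. It is \textbf{free} if $f^*T^{\log}$ is nef.
\end{definition}

If $I=\emptyset$, a log line is simply a rational curve in $\mathcal W$. Precomposing a free log line with $w\mapsto w^l$ gives a free log line.

\begin{lemma}\label{free}
A log line through a very general point is free. The deformations of a free log line $f$ with fixed contact orders form a smooth family with the following properties.
\begin{enumerate}[(i)]
\item Evaluation at any $w\neq\infty$ is a smooth map to $\mathcal W$.
\item The value $f(\infty)$, together with the leading coefficients of $f$ normal to the $D_j$ with $v_j>0$, defines a smooth map to a torus bundle over the end stratum.
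\item A general member avoids any given negligible set.
\end{enumerate}
\end{lemma}

\begin{proof}
The log lines with contact orders $v$ are the lifts through (\ref{artin}) of a fixed map $\PP^1\to\mathcal A$. Their deformations and obstructions are therefore $H^0$ and $H^1$ of $f^*T^{\log}$. For a curve through a very general point, generic smoothness shows that this bundle is generically generated by sections, and so it is nef; compare \cite[II.3.11]{Ko96}. If it is nef, then $H^1=0$ and $H^0$ surjects onto every fiber. This proves (i) and (ii). By (i) a general $f(\A^1)$ avoids a set of codimension two, and by (ii) a general $f(\infty)$ avoids a closed set containing no stratum.
\end{proof}

\subsection{Polynomial curves and discs}\label{polysection}

Let $X\subset\PP^N$ be smooth of dimension $n$ over an algebraically closed field $k$ of any characteristic, and let $D$ be a reduced snc divisor. Write $\hD\subset\hX\subset\A^{N+1}$ for the affine cones. By convention $0\in\hD$, even if $D$ is empty.

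\begin{definition}
A \textbf{polynomial curve} is a point $u_0\in\hX(k[w])$ that does not lie in $\hD(k[w])$. Its \textbf{degree} is the largest degree of its coordinates. A \textbf{disc smoothing} of $u_0$ is a point $u\in\hX(k[w][[s]])$ such that
\[u\equiv u_0\pmod s,\qquad u^{-1}(\hD)\subset\{s=0\}.\]
\end{definition}

A polynomial curve records a map $\PP^1\to X$, together with the positions and degrees of bubbles attached at the zeros of $u_0$. A disc smoothing glues these bubbles, with gluing parameter $s$, to form a disc in $X\setminus D$. Nothing is required at $w=\infty$.

For a complete Noetherian local ring $(A,\mathfrak m)$, let $A\langle w\rangle$ be the $\mathfrak m$-adic completion of $A[w]$. By Weierstrass preparation, an element whose reduction is a nonzero polynomial of degree $m$ is a unit times a monic polynomial $q\in A[w]$ of degree $m$. Moreover $A\langle w\rangle/(q)=A[w]/(q)$.

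A \textbf{projection} is a choice of linear coordinates $u=(u',u'')\in\A^{n+1}\times\A^{N-n}$ and of homogeneous polynomials $F=(F_1,\dots,F_{N-n})$ vanishing on $X$. Put $\delta=\det(\partial F/\partial u'')$. Where $\delta\neq0$, the cone $\hX$ is open and closed in $\{F=0\}$ and is \'etale over $\A^{n+1}$. Every point of $\hX\setminus0$ has $\delta\neq0$ for some projection. We always let $h$ denote a homogeneous multiple of $\delta$ that vanishes on $\hD$ but not on $\hX$.

\section{Affine lines in open varieties}\label{affinelines}

This section produces a disc smoothing in positive characteristic, transfers it to characteristic zero, and applies the gluing theorem.

\subsection{A finite dimensional model for discs}\label{truncsection}

Fix a projection and a polynomial $h$. For $e\geq4m$, let $\Xi_{m,e}$ be the scheme of pairs $(q,\bar u)$, where $q$ is a monic polynomial of degree $m$ and $\bar u$ is a vector of $N+1$ polynomials of degree at most $e$, subject to
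\[q\mid h(\bar u),\qquad q^4\mid F(\bar u).\]
Let $\Xi^\circ_{m,e}$ be the open subset on which $\bar u$ maps no root of $q$ into $\hD$.

\begin{lemma}\label{trunc}
Let $u_0$ be a polynomial curve of degree at most $e$. Suppose that $h(u_0)$ is nonzero of degree $m$, and let $q_0$ be the monic polynomial proportional to it. Then $u_0$ has a disc smoothing if and only if $(q_0,u_0)$ lies in the closure of $\Xi^\circ_{m,e}$. In that case it has a disc smoothing $u$ such that $u'$ is a polynomial in $w$ of degree at most $e$.
\end{lemma}

\begin{proof}
Given a disc smoothing $u$, let $q$ be the Weierstrass polynomial of $h(u)$. Let $\bar u$ be $u_0$ plus the remainder of $u-u_0$ on division by $q^4$. Then $\bar u\equiv u\pmod{sq^4}$. Thus $(q,\bar u)$ is a $k[[s]]$-point of $\Xi_{m,e}$ with closed point $(q_0,u_0)$ and generic point in $\Xi^\circ_{m,e}$.

Conversely, a point of the closure is the closed point of such an arc $(q,\bar u)$. In $k[w][[s]]$ the element $h(\bar u)$ is $q$ times a unit, so $\delta(\bar u)$ divides $q$. Since $F(u_0)=0$, we get
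\[F(\bar u)\in(sq^4)\subset\delta(\bar u)^2\cdot(sq^2).\]
We apply Tougeron's form of Newton's lemma \cite[Section 5]{Ar}: if $F(\bar u)\in\delta(\bar u)^2\mathfrak a$ with $\mathfrak a\subset(s)$, then $F(u)=0$ has a solution with $u'=\bar u'$ and $u''\equiv\bar u''\pmod{\delta(\bar u)\mathfrak a}$. In particular $u\equiv\bar u\pmod{sq^2}$.

The ring $k[w][[s]]$ is a domain, and $u$ sends the prime $(s)$ to a point of $\hX$ with $\delta\neq0$. Hence $u$ takes values in $\hX$. The element $h(u)$ is again $q$ times a unit, so $u^{-1}(\hD)\subset\{q=0\}$. On this set $u=\bar u$, and therefore $u^{-1}(\hD)\subset\{s=0\}$.
\end{proof}

\subsection{Bend and break}

\begin{proposition}\label{bb}
Suppose that $k$ has characteristic $p>0$. Let $\gamma:C\to X$ be a map from a smooth projective curve, with image not in $D$, such that $\kappa:=-(K_X+D)\cdot C>0$. Let $d_0>2n\deg(\gamma)/\kappa$. Then for all but finitely many $c\in C$ there is a polynomial curve $u_0$ that has a disc smoothing, satisfies $1\leq\deg u_0\leq d_0$, and has $u_0(0)$ equal to a nonzero vector over $\gamma(c)$.
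\end{proposition}

\begin{proof}
Suppose that the conclusion fails for infinitely many $c$. Let $g$ be the genus of $C$, and let $\gamma':C'\to X$ be the composite of $\gamma$ with a Frobenius morphism of degree $p^l$. Put $\alpha=p^l\deg\gamma$, and let $b$ be the largest integer with $nb<p^l\kappa+n(1-g)$. For large $l$ we have $b>0$ and $2\alpha/b\leq d_0$. Choose $c_1,\dots,c_b\in C'\setminus\gamma'^{-1}(D)$ over points at which the conclusion fails.

The maps $f:C'\to X$ with $f(c_i)=\gamma'(c_i)$ form a scheme of dimension at least $-p^lK_X\cdot C+n(1-g)-nb$ at $\gamma'$ \cite[II.1.7]{Ko96}. The condition $f^*D\geq\gamma'^*D$ is locally given by $p^lD\cdot C$ equations, and it forces $f^*D=\gamma'^*D$. By the choice of $b$, there is a nonconstant family of such maps over a smooth curve $T^\circ$.

Let $T$ be the smooth completion of $T^\circ$. The rational map $C'\times T\dashrightarrow\PP^N$ is given by sections of a line bundle $L$ with finite base scheme. The degree of $L$ is $\alpha$ on $C'\times\{t\}$. Its degree $\beta$ on $\{c\}\times T$ is positive because the family is nonconstant. The Hodge index theorem gives $L^2\leq2\alpha\beta$.

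On $\{c_i\}\times T$ the sections are a constant vector times one nonzero section of $L$. Let $x$ be a zero of this section, of order $a_x$. Summing over all $i$ and all zeros gives $\sum a_x=b\beta$. In local coordinates $(\zeta,s)$ on $C'\times T$ at $x$, write the vector of sections as $\sum_jU_j(s)\zeta^j$. Then $\ord U_0=a_x$, and some $U_j$ has order zero. Put
\[r=\max_{j\geq1}\frac{a_x-\ord U_j}{j}>0,\]
and let $d_x$ be the largest $j$ attaining the maximum. Note that $rd_x\leq a_x$. If $\zeta$ has weight $r$ and $s$ has weight $1$, all the sections have weighted order at least $a_x$. Two general members of the linear system therefore meet at $x$ with multiplicity at least $a_x^2/r\geq a_xd_x$. It follows that $\sum a_xd_x\leq2\alpha\beta$, so $d_x\leq2\alpha/b\leq d_0$ for some $x$.

At this point $x$, put
\[u=s^{-a_x}\sum_jU_j(s)\,(s^rw)^j,\]
after passing to a root of $s$ that makes the exponents integral. Then $u\in\hX(k[w][[s]])$. Its reduction $u_0$ has degree $d_x$, and $u_0(0)$ is a nonzero vector over $\gamma'(c_i)$. The locus $s\neq0$ maps into $(C'\setminus\gamma'^{-1}(D))\times T^\circ$, where the sections avoid $\hD$. So $u$ is a disc smoothing, contrary to the choice of $c_i$.
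\end{proof}

\subsection{Proof of Theorem \ref{logthm}}

\begin{proof}[Proof of Theorem \ref{logthm}]
If $X\setminus D$ is $\A^1$-uniruled, Lemma \ref{free} gives a free log line $f$. The section $\partial_wf$ of the nef bundle $f^*T^{\log}$ is nonzero and vanishes at $\infty$. Thus $(K_X+D)\cdot f<0$, and $K_X+D$ is not pseudoeffective.

Conversely, suppose that $K_X+D$ is not pseudoeffective. Choose a countable algebraically closed field $k_0\subset\C$ over which $X\subset\PP^N$, $D$, a projection and $h$ are defined. Call a complex point of $X$ \textit{generic} if it lies over the generic point of $X_{k_0}$. By (M4) there is a curve $\gamma:C\to X$ through a generic point with $(K_X+D)\cdot C<0$. All but countably many points of $\gamma(C)$ are then generic. Take $d_0$ as in Proposition \ref{bb}, and an integer $e\geq4d_0\deg h$.

Spread out these data over a finitely generated ring $\Lambda\subset\C$, so that all geometric fibers satisfy the hypotheses on $X$, $D$ and $\gamma$. Consider the polynomial curves $u_0$ over $\Lambda$ such that $1\leq\deg u_0\leq d_0$, $h(u_0(0))\neq0$, and $(q_0,u_0)$ lies in the closure of $\Xi^\circ_{m,e}$ over $\Lambda$, where $m=\deg h(u_0)$. They form a constructible set. So do the corresponding points $[u_0(0)]$, which form a subset $G\subset X_\Lambda$.

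By Proposition \ref{bb} and Lemma \ref{trunc}, $\gamma^{-1}(G)$ is dense in the fiber over every closed point of $\Spec\Lambda$. Being constructible, it contains all but finitely many complex points of $C$. Hence $G$ contains a generic complex point. Taking the closure of an open set commutes with the flat base change $\Lambda\to\C$. Lemma \ref{trunc} therefore gives a complex polynomial curve $u_0$ of positive degree that has a disc smoothing and passes through a generic point.

Theorem \ref{gluethm} now gives a field $k_1\supset k_0$ and a nonconstant map $\A^1_{k_1}\to X\setminus D$ that dominates $X_{k_0}$. Spreading it out over a $k_0$-variety shows that $X\setminus D$ is $\A^1$-uniruled.

Finally, a smooth affine variety has an snc compactification $(X,D)$ in which $D$ is the support of an effective ample divisor $H$. For small $\epsilon>0$ and a general effective $H'\sim_\Q H$ with small coefficients, the boundary $D-\epsilon H+\epsilon H'\sim_\Q D$ is klt and big. By (M3), $K_X+D$ is pseudoeffective if and only if the log Kodaira dimension is nonnegative.
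\end{proof}

\begin{corollary}\label{orbi}
Let $(X,B)$ be a standard pair with $X=X^\circ$. If $K_X+B$ is not pseudoeffective, then $(X,B)$ has a free log line.
\end{corollary}

\begin{proof}
Let $\mathcal B_i\subset\mathcal X$ be the $m_i$-th root of $B_i$, and let $\mathcal P\to\mathcal X$ be the fiber product of the bundles $\PP(\OO\oplus\OO(\mathcal B_i))$. Let $\partial\mathcal P$ be the union of the zero divisors, the infinity divisors and the preimages of the $D_j$. Then $K_{\mathcal P}+\partial\mathcal P$ is the pullback of $K_X+B$, so it is not pseudoeffective. The stabilizers of $\mathcal X$ act faithfully on $\bigoplus\OO(\mathcal B_i)$, so $P=\mathcal P\setminus\partial\mathcal P$ is a smooth variety.

Choose an snc compactification of $P$ that maps to the coarse space of $\mathcal P$. Its log canonical class pushes forward to $K_{\mathcal P}+\partial\mathcal P$, and so is not pseudoeffective. By Theorem \ref{logthm}, $P$ is $\A^1$-uniruled. As $P$ is a torus bundle over $\mathcal X\setminus\bigcup D_j$, these affine lines project to nonconstant ones. Since $\mathcal X$ is proper, they extend to $\PP^1$ after precomposition with some $w\mapsto w^l$. Now apply Lemma \ref{free}.
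\end{proof}

\section{Rational curves in the smooth locus}\label{smoothlocus}

Theorems \ref{fanothm} and \ref{gwthm} will follow from the next statement, which is proved by induction on dimension. Recall that a log line lies over the snc locus by definition.

\begin{theorem}\label{dltthm}
Let $(W,B)$ be a standard pair and $\psi:W\to S$ a surjective morphism with connected fibers. If $K_W+B$ is not pseudoeffective on a very general fiber, then some free log line is contracted by $\psi$.
\end{theorem}

Corollary \ref{orbi} gives such a curve on a resolution. We will carry it through the program (M2), moving its end off the exceptional locus before each step.

\subsection{Strata of an extremal contraction}

Throughout this subsection $(X,B)$ is a $\Q$-factorial standard pair.

\begin{lemma}\label{adj}
For each stratum $V$, the pair $(V,B_V)$ is standard. Moreover, $\mathcal X$ is an open substack of a smooth Deligne-Mumford stack $\mathcal X'$ with the following properties. Its coarse space is open in $X$, the $D_j$ form an snc divisor on it, and its stratum over $V$ agrees with the stack $\mathcal V$ of $(V,B_V)$ outside a negligible subset of $V$.
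\end{lemma}

\begin{proof}
Let $\mathcal X_1$ be the quotient stack of $\Spec_X\bigoplus_{a\in\Z^I}\OO(\sum a_jD_j)$ by $\Gm^I$. It is an isomorphism over $X^\circ$, and locally it is the quotient of a finite cover that is \'etale in codimension one. So $(\mathcal X_1,B)$ is dlt, and in particular Cohen-Macaulay. The $D_j$ are Cartier on it.

Let $\eta$ be a point of codimension one in a stratum of $\mathcal X_1$. We claim that the pair is snc at $\eta$. This is clear if $\eta$ is the generic point of a stratum, so suppose it is not. The intersection of the $D_j$ through $\eta$ is Cohen-Macaulay and generically reduced, hence reduced. It is normal, hence regular at $\eta$. Therefore $\mathcal X_1$ is regular at $\eta$ and the $D_j$ cross normally there. By adjunction, the rest of $B$ restricts to the stratum with coefficient less than $1$ at $\eta$. Each $B_i$ has coefficient at least $1/2$. So at most one $B_i$ passes through $\eta$, and it meets the stratum transversally. This proves the claim.

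Let $\mathcal X'$ be obtained from the snc locus of $(\mathcal X_1,B)$ by taking the roots of the $B_i$. Its stratum over $V$ is smooth and contains all points of codimension one. It has trivial stabilizers at the generic points of strata, and its log canonical class is the pullback of $K_V+B_V$. A prime divisor of $V$ that is not a stratum thus has coefficient $1-1/m$ in $B_V$, where $m$ is the order of its generic stabilizer. Near its generic point the stack is the $m$-th root stack. This proves the lemma.
\end{proof}

Let $\phi:X\to Z$ be the birational contraction of a $(K_X+B)$-negative extremal ray $R$. Put $I^+=\{j:D_j\cdot R>0\}$. Call a stratum $V$ \textbf{contracted} if $\dim\phi(V)<\dim V$.

\begin{lemma}\label{strata}
Let $V\subset\Exc(\phi)$ be a stratum and let $J=\{j:V\subset D_j\}$.
\begin{enumerate}[(a)]
\item If $I^+=\emptyset$ or $I^+\not\subset J$, then $V$ is contracted.
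\item Suppose that $\emptyset\neq J_0\subset I^+\subset J$. Let $V'$ be the component of $\bigcap_{j\in J\setminus J_0}D_j$ containing $V$. Then $V'$ is contracted and $V'\cap\bigcap_{j\in J_0}D_j=V$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $j\notin I^+$, then a contracted curve that meets $D_j$ lies in $D_j$. This proves (a) when $I^+=\emptyset$. If $j\in I^+\setminus J$, then every fiber through a point of $V$ meets $D_j$. By (\ref{conn}) we get $\phi(V\cap D_j)=\phi(V)$, so $V$ is contracted.

For (b) we first prove the following.
\begin{quote}
($*$) Let $W$ be a stratum on which $\phi$ is generically finite. Let $T$ be a component of the intersection of $W$ with $r\geq1$ divisors $D_j$, $j\in I^+$, that do not contain $W$. Then the fiber $\Gamma$ of $\phi|_W$ through a general point $x\in T$ is $\{x\}$.
\end{quote}
The fiber $\Gamma$ is connected by (M1). If $r=1$, then $T$ is a connected component of $D_j\cap W$, so it is a $\Q$-Cartier and $\phi$-nef divisor on $W$. By the negativity lemma it is not exceptional, which gives ($*$).

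If $r\geq2$, let $W_1,W_2\supset T$ be components of the intersections of $W$ with two of the divisors. By the case $r=1$, $\phi$ is generically finite on each $W_i$. By induction $\Gamma\cap W_i=\{x\}$, and by (\ref{conn}) $\Gamma$ meets no other component of these two intersections. The divisors are $\phi$-ample, so $\dim\Gamma\leq1$ and every curve in $\Gamma$ passes through $x$. The ideal sheaf $\mathcal I$ of $W_1\cup W_2$ is invertible near $\Gamma$. On a curve $C\subset\Gamma$ it has degree at most $-2$, so $H^1(C,\mathcal I|_C)\neq0$. But $R^1\phi_*\mathcal I=0$ by (M1), and $R^2\phi_*$ vanishes near $\phi(x)$ for all coherent sheaves on $W$. So there is no such $C$, which proves ($*$).

Let $V_0$ be the component of $\bigcap_{j\in J\setminus I^+}D_j$ containing $V$. It contains every contracted curve that meets $V$. By ($*$) it is contracted. Every fiber of $\phi|_{V_0}$ then meets each $D_j$ with $j\in I^+$, and by (\ref{conn}) the set $V_0\cap\bigcap_{j\in I^+}D_j$ maps onto $\phi(V_0)$. Its components are disjoint, so they have disjoint images. Hence $V$ is its only component and $\phi(V)=\phi(V_0)$. Since $V\subsetneq V'\subset V_0$, part (b) follows.
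\end{proof}

\subsection{Moving the end of a log line}\label{movesection}

\begin{proposition}\label{move}
Let $(X,B)$, $R$ and $\phi$ be as above, and suppose that $D_j\cdot R<0$ for some $j$. Assume Theorem \ref{dltthm} in dimensions less than $\dim X$. If $f$ is a free log line, then there is a free log line that avoids $\Exc(\phi)$ and has numerical class in $\Z_{>0}[f]+R$.
\end{proposition}

\begin{proof}
Let $v$ be the contact orders of $f$, let $J=\{j:v_j>0\}$, and let $V$ be the end stratum. The exceptional locus lies in every $D_j$ with $D_j\cdot R<0$. If $V\not\subset\Exc(\phi)$, a general deformation of $f$ therefore avoids it. So assume $V\subset\Exc(\phi)$. Then $J$ contains every $j$ with $D_j\cdot R<0$.

We distinguish the two cases of Lemma \ref{strata}. In case (a) put $V'=V$. Otherwise $\emptyset\neq I^+\subset J$. In this case (b), let $J_0$ be the set of $j\in I^+$ that minimize $v_j/(D_j\cdot R)$, and define $V'$ as in the lemma. In both cases $V'$ is a contracted stratum of dimension less than $\dim X$, and $-(K_{V'}+B_{V'})$ is $\phi$-ample. By assumption $(V',B_{V'})$ has a free log line $g$ contracted by $\phi$. By Lemmas \ref{free} and \ref{adj} we may regard it as a map to $\mathcal X'$. On a stratum, $T^{\log}$ is an extension of the log tangent bundle of the stratum by a trivial bundle. So $g^*T^{\log}$ is nef.

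Put $r_j=D_j\cdot g$. After precomposing $f$ and $g$ with suitable powers of $w$, we may assume that
\begin{equation}\label{newcontact}
v_j+r_j\geq0\ \text{ for all }j,\qquad v_j+r_j=0\ \text{ for some }j\text{ with }r_j<0.
\end{equation}
We now construct a family $\mathcal C$ of genus zero curves over a pointed smooth curve with parameter $s$. It has smooth general fiber, a section $\sigma$, and effective Cartier divisors $\Delta_j$. We also construct a map $f_0$ from the central fiber to $\mathcal X'$.

\medskip\noindent\underline{Case (a)}: The central fiber is $C_0\cup C_1$, the surface $\mathcal C$ is smooth, and $\sigma$ meets $C_1$. By Lemma \ref{free} we can deform $f$ and $g$ so that $f(\infty)=g(0)$ is a general point of $V$. Let $f_0$ be $f$ on $C_0$ and $g$ on $C_1$, with $\sigma$ at the point $\infty$ of $C_1$. Put
\[\Delta_j=v_jC_1+(v_j+r_j)\sigma.\]

\noindent\underline{Case (b)}: Write $v_j/r_j=b/a$ for $j\in J_0$, with $a$ and $b$ positive integers. The central fiber is a chain $C_0\cup G\cup C_1$, and $\sigma$ meets $G$. The surface has equation $xy=s^a$ at $C_0\cap G$ and $xy=s^b$ at $G\cap C_1$. By Lemma \ref{strata} the end stratum of $g$ is $V$, so we can arrange that $f(\infty)=g(\infty)$ is a general point of $V$. Let $f_0$ be $f$ on $C_0$, constant on $G$, and $g$ on $C_1$, with both nodes at $\infty$. Put
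\[\Delta_j=av_jG+(av_j-br_j)C_1+(v_j+r_j)\sigma.\]
This divisor is Cartier, because the coefficients at the two nodes differ by multiples of $a$ and $b$ respectively. The coefficient of $C_1$ is nonnegative. It is positive exactly for $j\in J\setminus J_0$, that is, when $g$ lies in $D_j$.

\medskip
In both cases $\OO(\Delta_j)$ has degree $v_j$ on $C_0$ and $r_j$ on $C_1$. In case (b) it has degree $0$ on $G$. So its restriction to the central fiber is isomorphic to $f_0^*\OO(D_j)$. The two canonical sections vanish identically on the same components, and have the same divisor on the others. They therefore agree up to a scalar on each connected component of their nonvanishing locus.

That locus is connected, except when $j\in J_0$ in case (b). There we get two scalars, whose ratio is proportional to the leading coefficient of $f$ normal to $D_j$. Requiring all these ratios to be $1$ identifies the $\Gm^{J_0}$-bundle of leading coefficients of $f$ over the open part of $V$ with that of $g$. By Lemma \ref{free}(ii) both families dominate these bundles, so we may choose $f$ and $g$ with all the ratios equal to $1$.

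Thus the $\Delta_j$ define a map $\mathcal C\to\mathcal A$, and $f_0$ lifts it through the smooth morphism $\mathcal X'\to\mathcal A$ on the central fiber. The bundle $f_0^*T^{\log}$ is nef on each component of a tree of rational curves. Hence
\[H^1(f_0^*T^{\log})=H^1(f_0^*T^{\log}(-\sigma))=0.\]
The algebraic stack of lifts \cite{Ol} is therefore smooth over the base curve at $f_0$, and nearby lifts are free. We obtain a free log line in $\mathcal X'$ of class $[f]+[g]$ with contact orders $v+r$. By the argument of Lemma \ref{free}(iii), a general deformation lies in $\mathcal X$. By (\ref{newcontact}) it avoids a divisor that contains $\Exc(\phi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dltthm}]
We use induction on $\dim W$; the statement is empty in dimension zero. Take $\mu:X\to W$ as in (M2). On a very general fiber of $\psi\mu$, the divisor $K_X+B_X$ pushes forward to the restriction of $K_W+B$, so it is not pseudoeffective. By Corollary \ref{orbi} this fiber is covered by log lines. One of them passes through a very general point of $X$, and so it is a free log line of $(X,B_X)$.

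Run the program (M2). Every extremal ray that occurs is negative on the transform of $E$, and hence on some $D_j$. Proposition \ref{move} carries a free log line across each step. The rays are contracted over $W$, so the new log line is still contracted over $S$. The last model is small and crepant over $W$ and is an isomorphism over $W^\circ$. Its strata map onto strata, so the preimage of $W\setminus W^\circ$ is negligible. Lemma \ref{free}(iii) completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{fanothm}}

\begin{proof}[Proof of Theorem \ref{fanothm}]
Put $B=\sum(1-1/m_i)B_i$, and call a free log line of $(Y,B)$ a \textit{free curve}. General free curves avoid any subset of codimension two. By (M3) we may thus assume that $Y$ is $\Q$-factorial, so that $(Y,B)$ is a standard pair with $I=\emptyset$. In case (i) the divisor $K_Y+B$ is not pseudoeffective, and Theorem \ref{dltthm} applies.

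In case (ii), Kodaira's lemma lets us enlarge $\Delta$ so that the pair is still klt and $-(K_Y+\Delta)$ is ample. We claim that for every divisor $L$ that is not pseudoeffective, there is a free curve $g$ with
\begin{equation}\label{negcurve}
L\cdot g<0.
\end{equation}
For small rational $\epsilon>0$ there is a klt boundary $\Theta\geq\Delta$ with $K_Y+\Theta\sim_\Q\epsilon L$. By (M3) there is a birational contraction $Y\dashrightarrow Y'$ to a Mori fiber space for $K_Y+\Theta$. The transform of $(Y,B)$ is klt, and its log canonical class is not pseudoeffective on a general fiber. Theorem \ref{dltthm} gives a free curve in a fiber. The inverse map $Y'\dashrightarrow Y$ is an open embedding outside codimension two. So a general such curve lifts to $Y$ with the same intersection numbers. This proves (\ref{negcurve}).

The rest is the usual quotient argument. For an irreducible component of the space of free curves, let $\Gamma\subset Y\times Y$ be the closure of the set of pairs of points lying on one of its members. Choose the component so that $\dim\Gamma$ is maximal. We must show that $\Gamma=Y\times Y$.

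Let $g$ be a general member of any component. Attach to it at $g(\infty)$ a general curve $f$ of the chosen component passing through that point. The union of two free curves can be smoothed to a free curve. The resulting component has a set $\Gamma'$ containing $\Gamma$, so $\Gamma'=\Gamma$ by maximality. Hence every point of $f$ lies in the fiber $\Gamma_{g(0)}$. It follows that $\Gamma_{g(\infty)}\subset\Gamma_{g(0)}$, and by symmetry the two are equal. So the rational map $y\mapsto\Gamma_y$ to the Hilbert scheme contracts $g$.

If $\Gamma\neq Y\times Y$, this map is nonconstant, because $y\in\Gamma_y$. Then some nonconstant rational function is constant on a general member of every component. Its divisor of zeros $M$ is nonzero and effective. A general free curve avoids the indeterminacy locus of the function and does not lie in $M$, so it has degree zero on $M$. This contradicts (\ref{negcurve}) for $L=-M$.
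\end{proof}

\subsection{Gromov-Witten invariants}\label{gwsection}

\begin{proof}[Proof of Theorem \ref{gwthm}]
Write $a=a(X,H)$. The $K_X$-minimal model program with scaling of $H$ ends with a Mori fiber space on whose fibers the transform of $K_X+aH$ is trivial. As in the proof of (\ref{negcurve}), Theorem \ref{dltthm} gives a free rational curve on $X$ whose class satisfies $c_1(\beta)=aH\cdot\beta$. Every free rational curve satisfies $2\leq c_1(\beta)\leq aH\cdot\beta$.

Now fix any $\beta$ with $c_1(\beta)\geq\max(2,aH\cdot\beta)$, an embedding $X\subset\PP^N$, and a very general point $x$. Let $G$ be the stack of genus zero stable maps to $\PP^1\times X$ of class $(1,\beta)$ that have no bubble over $\infty$ and send $\infty$ to $x$. It has virtual dimension $c_1(\beta)$. Let $\C^*$ rotate $\PP^1$, with equivariant parameter $z$. The fixed locus is $ev^{-1}(x)\subset\overline{\mathcal M}_{0,1}(X,\beta)$, and its virtual normal bundle has Euler class $z(z-\psi)$ \cite{Gi,GP}. By localization,
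\[\int_{[G]^{vir}}1=N_\beta\,z^{-c_1(\beta)}.\]
Replacing bubbles by zeros defines a proper equivariant map from $G$ to the affine space of polynomial vectors of degree $\deg\beta$ with a fixed leading coefficient over $x$ \cite{Gi}. All weights on this affine space are positive.

Consider the image of the maps with main component of class $\beta'$ and bubble trees of classes $\gamma_1,\dots,\gamma_l$, where $l\geq1$. The main component passes through $x$, so it is free or constant and moves in dimension $c_1(\beta')\leq aH\cdot\beta'$. Fix the main component. If the position of the $i$-th bubble can still move, then this bubble passes through a very general point. It then contains a free curve, and $aH\cdot\gamma_i\geq2$. In any case $aH\cdot\gamma_i>0$. So the image has dimension less than $aH\cdot\beta\leq c_1(\beta)$.

The maps without bubbles are unobstructed and embed in the affine space. Therefore $[G]^{vir}$ pushes forward to the fundamental class of their closure. If there are no such maps, then $N_\beta=0$. This is always the case when $c_1(\beta)>aH\cdot\beta$. Otherwise $N_\beta$ is the equivariant multiplicity of a nonempty cone with positive weights, so it is positive.

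The last assertion holds because algebraic and symplectic Gromov-Witten invariants agree \cite{Si}, and genus zero descendant invariants are determined by the primary ones.
\end{proof}

\section{Obstructed gluing}\label{gluing}

\subsection{Overview and statement of main results}

Let $X\subset\PP^N$ and $D$ be as in Section \ref{polysection}, defined over an algebraically closed field $k_0$ of characteristic zero. A polynomial curve over an algebraically closed extension $k$ is \textbf{generic} if the induced rational map $\A^1_k\dashrightarrow X_{k_0}$ is dominant. For example, a curve through a point lying over the generic point of $X_{k_0}$ is generic.

\begin{theorem}\label{gluethm}
Let $u_0$ be a generic polynomial curve of degree $d$ that has a disc smoothing. Then $u_0$ is a specialization of a generic polynomial curve $u_1$ of degree $d$, defined over an extension $k_1$ of $k$, that does not meet $\hD$. If $d>0$, then $u_1$ defines a nonconstant map $\A^1_{k_1}\to X\setminus D$.
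\end{theorem}

The proof compares two dimension estimates. In Section \ref{thick} we thicken the space of polynomial curves by letting $u'$ have degree larger than $d$. The extra coefficients play the role of a Kuranishi section. The disc smoothing selects a component of the thickened space, and Krull's theorem bounds from below the dimension of the zero set in that component. In Section \ref{tangent} we bound the same dimension from above by the Euler characteristic of a sheaf of first order deformations. The bounds force equality, and in Section \ref{finish} we show that equality is impossible if a bubble remains.

Choose a projection over $k_0$ such that $\delta$ does not vanish at the leading coefficient of $u_0$. Choose $h$ over $k_0$ with $h(u_0)\neq0$. Put $m=\deg h(u_0)$ and fix $e\geq\max(4m,d)$.

\subsection{The thickened space}\label{thick}

Let $P$ be the power series ring over $k$ in $M=(n+1)(e+1)$ variables, and let $u'\in P[w]^{n+1}$ be the universal deformation of $u_0'$ of degree at most $e$. By Hensel's lemma, $F(u',u'')=0$ has a unique solution $u''$ deforming $u_0''$ in the completion of $P[w,1/\delta(u_0)]$. It takes values in $\hX$. Expand $u''$ in a $k$-basis of $k[w,1/\delta(u_0)]$ that contains the monomials $w^j$, $j\geq0$. Let $A$ be the quotient of $P$ by the coefficients of all the other basis elements.

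We obtain $u\in\hX(A\langle w\rangle)$. By construction it is universal among deformations of $u_0$ with $\deg u'\leq e$ over complete Noetherian local $k$-algebras with residue field $k$. Let $q\in A[w]$ be the Weierstrass polynomial of $h(u)$.

The scheme $u^{-1}(\hD)$ lies in $\{q=0\}$, so its image in $\Spec A$ is closed. Lemma \ref{trunc} gives a homomorphism $A\to k[[s]]$ whose kernel is not in this image. Hence there is a minimal prime $\mathfrak q$ of $A$ that is not in the image. Let $A'=A/\mathfrak q$, with fraction field $K$.

Let $\mathcal R$ be the cokernel of the differential $T_{\hX\setminus0}\to\OO^{n+1}$ of the projection. It is killed by $\delta$. Indeed, for any $\xi'$ the polynomial vector field
\begin{equation}\label{adjugate}
\Big(\delta\,\xi',\ -\operatorname{adj}\Big(\frac{\partial F}{\partial u''}\Big)\frac{\partial F}{\partial u'}\,\xi'\Big)
\end{equation}
is tangent to $\hX$. Let $\rho$ be the dimension over $K$ of the pullback of $\mathcal R$ by $u:\Spec K[w]/(q)\to\hX\setminus0$.

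\begin{lemma}\label{lower}
$\dim A'\geq M-\rho$.
\end{lemma}

\begin{proof}
Let $\mathcal N\subset A\langle w\rangle^{N+1}$ be the kernel of the Jacobian matrix, evaluated at $u$, of a set of generators of the ideal of $\hX$. Let $Q$ be the cokernel of the projection $\mathcal N\to A\langle w\rangle^{n+1}$. Away from the zeros of $u$ it equals $u^*\mathcal R$, so $\dim_KQ\otimes_AK=\rho$. By (\ref{adjugate}), $Q$ is killed by $q$, so it is spanned by polynomial vectors of degree at most $e$. The universal property, applied to $A[\epsilon]/(\epsilon^2)$, identifies the continuous $k$-derivations of $A$ with the elements $\xi\in\mathcal N$ such that $\deg\xi'\leq e$. This gives an exact sequence
\[\Der_k(A)\to A^M\to Q\to0,\]
in which the first map evaluates a derivation on the variables of $P$. Its image spans a subspace of dimension $M-\rho$ in $K^M$.

In characteristic zero a derivation preserves minimal primes \cite{Se}, so these derivations descend to $A'$. The domain $A'$ is finite over a power series ring in $\dim A'$ variables, and a continuous $k$-derivation is determined by its values on those variables. Thus $M-\rho\leq\dim A'$.
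\end{proof}

We now cut down $A'$ in two steps. First set to zero the $(n+1)(e-d)$ coefficients of $u'$ of degree greater than $d$. Over the quotient, $u''$ is also a polynomial of degree at most $d$. To see this, pass to an Artinian quotient $\bar A$, and put $\zeta=1/w$ and $\tilde u=\zeta^du$. Then $F(\tilde u)=0$, the vector $\tilde u'$ has entries in $\bar A[[\zeta]]$, and $\delta(\tilde u_0)$ is a unit of $k[[\zeta]]$. Hensel's lemma gives a solution for $\tilde u''$ in $\bar A[[\zeta]]$, and it is the only solution deforming $\tilde u_0''$ in $\bar A((\zeta))$.

Next let $x$ be a local equation of $\hD$ at $\tilde u_0(0)$, and put $v=\ord_\zeta x(\tilde u_0)$. Set the first $v$ coefficients of $x(\tilde u)$ to zero. Then $x(\tilde u)$ is $\zeta^v$ times a unit.

Let $\mathfrak r$ be a prime of $A'$ that is minimal over all these equations. Put $A_1=A'/\mathfrak r$, and let $u_1$ be the image of $u$ over the fraction field of $A_1$. It is a polynomial curve of degree $d$. It specializes to $u_0$, so it is generic. Put
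\[\chi_0=(n+1)(d+1)-\rho-v.\]
By Lemma \ref{lower} and Krull's theorem, $\dim A_1\geq\chi_0$. The ring $A_1$ is a quotient of the completed local ring at $u_0$ of the $k$-variety with generic point $u_1$. Therefore the field $k_0(u_1)$ generated by the coefficients of $u_1$ satisfies
\begin{equation}\label{lowerbound}
\trdeg_{k_0}k_0(u_1)\geq\trdeg_kk(u_1)\geq\dim A_1\geq\chi_0.
\end{equation}

\begin{lemma}\label{roots}
Every point of $\A^1$ at which $u_1$ meets $\hD$ or $\{\delta=0\}$ is a root of the image $q_1$ of $q$.
\end{lemma}

\begin{proof}
Regard $u$ as a section of $\OO(d)^{N+1}$ on $\PP^1_{A_1}$. The preimage of $\hD\cup\{\delta=0\}$ is proper over $A_1$ with finite closed fiber. So it is finite over $A_1$, and is a disjoint union of local schemes. Near the point $\infty$ of the closed fiber, $\delta(\tilde u)$ is a unit and $x(\tilde u)$ is $\zeta^v$ times a unit. The piece at that point is therefore supported on the section at infinity. The other pieces lie in $\Spec A_1\langle w\rangle$, where $h(u)$ is $q$ times a unit.
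\end{proof}

\subsection{The sheaf of first order deformations}\label{tangent}

Choose an algebraically closed field $k_1\supset k$ and an injective local $k$-homomorphism $A'_{\mathfrak r}\to k_1[[s]]$. If $\mathfrak r\neq0$, one is obtained by completing a discrete valuation ring that dominates $A'_{\mathfrak r}$ and extending its residue field. If $\mathfrak r=0$, take $k_1\supset K$. From now on we regard $u_1$ as a curve over $k_1$.

For a root $p\in k_1$ of $q_1$, put $R_p=k_1[[w-p,s]]$. The image of $q$ lies in the maximal ideal of $R_p$. So there is a homomorphism
\[A\langle w\rangle\to\varprojlim_jA[w]/(q^j)\to R_p.\]
It sends $u$ to a point $u_p\in\hX(R_p)$ that reduces to $u_1$ modulo $s$. By the choice of $\mathfrak q$,
\begin{equation}\label{punctual}
u_p^{-1}(\hD)\subset\{s=0\}\cap\{q=0\},\ \text{ which is the closed point of }\Spec R_p.
\end{equation}

Let $\mathcal N_p\subset R_p^{N+1}$ be the kernel of the Jacobian matrix of the ideal of $\hX$ at $u_p$. It is a reflexive module of rank $n+1$ over a regular local ring of dimension two, so it is free. The cokernel $Q_p$ of the projection $\mathcal N_p\to R_p^{n+1}$ is killed by $q$. Hence the projection is injective modulo $s$, and $Q_p$ is a finite free $k_1[[s]]$-module. After inverting $s$ we have $Q_p=u_p^*\mathcal R$ by (\ref{punctual}). Since $k_1[[s]][w]/(q)=\prod_pR_p/(q)$, the ranks of the $Q_p$ add up to $\rho$. Thus the lattices
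\[\mathcal N_p/s\mathcal N_p\subset k_1[[w-p]]^{n+1}\]
have total colength $\rho$.

At $\infty$, the projection identifies the completed stalk of $\OO(d)^{n+1}$ with $\tilde u_1^*T_{\hX}$. Since $D$ is snc, the sublattice $\tilde u_1^*T_{\hX}(-\log\hD)$ has colength $v$.

Let $\mathcal E\subset\OO_{\PP^1}(d)^{n+1}$ be the subsheaf defined by these lattices at the roots of $q_1$ and at $\infty$, with no condition elsewhere. Then
\begin{equation}\label{euler}
\chi(\mathcal E)=\chi_0.
\end{equation}

\begin{lemma}\label{generate}
The sheaf $\mathcal E$ is generated by the global sections
\[u_1',\qquad\partial_wu_1',\qquad\partial u_1'\quad(\partial\in\Der_{k_0}(k_1)),\]
where $\partial$ acts on the coefficients of $u_1'$.
\end{lemma}

\begin{proof}
We first check that these are sections of $\mathcal E$. Each $\partial$ extends to a continuous derivation of $R_p$ with $\partial w=\partial s=0$. The equations of $\hX$ are homogeneous and are defined over $k_0$. Hence $u_p$, $\partial_wu_p$ and $\partial u_p$ lie in $\mathcal N_p$, which gives the condition at $p$.

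At $\infty$ the three sections correspond to
\[\tilde u_1,\qquad\zeta\,(d\cdot\tilde u_1-\zeta\partial_\zeta\tilde u_1),\qquad\partial\tilde u_1.\]
The Euler field is logarithmic because the components of $\hD$ are cones. If $x_j$ is a local equation over $k_0$ of one of these components, then $\partial$ and $\zeta\partial_\zeta$ do not lower the order of $x_j(\tilde u_1)$. So all three sections are logarithmic.

Let $\mathcal T\subset\mathcal E$ be the subsheaf that they generate. Since $u_1$ is generic, the map $(\lambda,w)\mapsto\lambda u_1(w)$ dominates $\hX_{k_0}$. In characteristic zero, the $k_0$-derivations of $k_1(\lambda,w)$ therefore span the tangent space of $\hX$ at the generic point. So $\mathcal T$ has rank $n+1$, and $\mathcal E/\mathcal T$ has finite length. Moreover $H^1(\mathcal T)=0$, because $\mathcal T$ is a globally generated sheaf on $\PP^1$.

The vectors $\partial u_1$ span a $k_1$-vector space of dimension $\trdeg_{k_0}k_0(u_1)$. The same is true of the $\partial u_1'$, since $\delta(u_1)\neq0$. Combining this with (\ref{lowerbound}) and (\ref{euler}) gives
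\[\chi_0\leq\trdeg_{k_0}k_0(u_1)\leq h^0(\mathcal T)=\chi(\mathcal T)=\chi_0-\operatorname{length}(\mathcal E/\mathcal T).\]
Hence $\mathcal T=\mathcal E$.
\end{proof}

\subsection{Proof of Theorem \ref{gluethm}}\label{finish}

\begin{proof}
By Lemma \ref{roots} it suffices to show that $u_1(p)\notin\hD$ for each root $p$ of $q_1$.

By Lemma \ref{generate} and Nakayama's lemma, $\mathcal N_p$ is generated by $u_p$, $\partial_wu_p$ and the $\partial u_p$. The derivative $\partial_su_p$ with respect to the gluing parameter also lies in $\mathcal N_p$. So there are an element $\lambda\in R_p$ and a derivation $\theta$ of $R_p$ with $\theta s=0$ such that
\[(\partial_s-\theta)u_p=\lambda u_p.\]
The derivation $\partial_s-\theta$ thus preserves the ideal $\mathfrak a$ generated by the coordinates of $u_p$, and it sends $s$ to $1$. By (\ref{punctual}), $\mathfrak a$ contains a power $s^j$. Applying the derivation $j$ times gives $j!\in\mathfrak a$. Hence $\mathfrak a$ is the unit ideal, that is, $u_1(p)\neq0$.

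Away from the origin $\hD$ is a Cartier divisor, so $u_p^{-1}(\hD)$ is defined by one equation in the two dimensional local ring $R_p$. By (\ref{punctual}) it is empty. Therefore $u_1$ does not meet $\hD$. In particular it has no zeros, so it defines a map $\PP^1\to X$ of degree $d$ that sends $\A^1$ into $X\setminus D$.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[Am]{Am} F. Ambro, \emph{Quasi-log varieties}, Proc. Steklov Inst. Math. \textbf{240} (2003).

\bibitem[Ar]{Ar} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).

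\bibitem[Bi]{Bi} C. Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES \textbf{115} (2012).

\bibitem[Brn]{Brn} L. Braun, \emph{The local fundamental group of a Kawamata log terminal singularity is finite}, Invent. Math. \textbf{226} (2021).

\bibitem[Brv]{Brv} A. Braverman, \emph{Instanton counting via affine Lie algebras I}, arXiv:math/0401409.

\bibitem[Cam]{Cam} F. Campana, \emph{Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des vari\'et\'es k\"ahl\'eriennes compactes}, J. Inst. Math. Jussieu \textbf{10} (2011).

\bibitem[Cas]{Cas} R. Castellano, \emph{Smoothness of Kuranishi atlases on Gromov-Witten moduli spaces}, arXiv:1511.04350.

\bibitem[CLT]{CLT} Q. Chen, B. Lehmann and S. Tanimoto, \emph{Campana rational connectedness and weak approximation}, preprint, 2024.

\bibitem[CZ]{CZ} Q. Chen and Y. Zhu, \emph{$\A^1$-curves on log smooth varieties}, J. Reine Angew. Math. \textbf{756} (2019).

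\bibitem[dFKX]{dFKX} T. de Fernex, J. Koll\'ar and C. Xu, \emph{The dual complex of singularities}, Adv. Stud. Pure Math. \textbf{74} (2017).

\bibitem[Dr]{Dr} V. Drinfeld, \emph{On the Grinberg-Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem[Fu]{Fu} O. Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. \textbf{47} (2011).

\bibitem[Gi]{Gi} A. Givental, \emph{Equivariant Gromov-Witten invariants}, Int. Math. Res. Not. (1996).

\bibitem[GK]{GK} M. Grinberg and D. Kazhdan, \emph{Versal deformations of formal arcs}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[GP]{GP} T. Graber and R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. \textbf{135} (1999).

\bibitem[HM]{HM} C. Hacon and J. McKernan, \emph{On Shokurov's rational connectedness conjecture}, Duke Math. J. \textbf{138} (2007).

\bibitem[JLR]{JLR} E. Jovanovic, B. Lehmann and E. Riedl, \emph{Free curves and fundamental groups}, preprint, 2025.

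\bibitem[KM]{KM} S. Keel and J. McKernan, \emph{Rational curves on quasi-projective surfaces}, Mem. Amer. Math. Soc. \textbf{140} (1999), no. 669.

\bibitem[Ko96]{Ko96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Ko13]{Ko13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem[LZ]{LZ} S. Lu and D.-Q. Zhang, \emph{Positivity criteria for log canonical divisors and hyperbolicity}, J. Reine Angew. Math. \textbf{726} (2017).

\bibitem[MM]{MM} Y. Miyaoka and S. Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. \textbf{124} (1986).

\bibitem[MS]{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, American Mathematical Society, 2012.

\bibitem[Ol]{Ol} M. Olsson, \emph{Hom-stacks and restriction of scalars}, Duke Math. J. \textbf{134} (2006).

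\bibitem[Se]{Se} A. Seidenberg, \emph{Differential ideals in rings of finitely generated type}, Amer. J. Math. \textbf{89} (1967).

\bibitem[Si]{Si} B. Siebert, \emph{Algebraic and symplectic Gromov-Witten invariants coincide}, Ann. Inst. Fourier \textbf{49} (1999).

\bibitem[Sv]{Sv} R. Svaldi, \emph{Hyperbolicity for log canonical pairs and the cone theorem}, Selecta Math. \textbf{25} (2019).

\bibitem[Ti]{Ti} Z. Tian, \emph{Towards the symplectic Graber-Harris-Starr theorems}, arXiv:1208.4340.

\bibitem[Vo]{Vo} C. Voisin, \emph{Rationally connected 3-folds and symplectic geometry}, arXiv:0801.1396.

\bibitem[Zh]{Zh} Q. Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. \textbf{590} (2006).

\end{thebibliography}

\end{document}
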